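# A generalized manifold whose product with a line is not a manifold

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every $n\ge5$ we construct a cell-like decomposition of $\mathbb R^n$ with $n$-dimensional quotient $X$ such that $X\times\mathbb R$ is not a manifold. This answers the product with a line problem in the negative. The same construction gives a compact absolute retract $X$ such that $X\times I^2$ is the Hilbert cube but $X\times I$ is not.

## 1. Introduction

Let $X$ be the quotient of an $n$-manifold by a cell-like upper semicontinuous decomposition, and assume $\dim X<\infty$. (This assumption is not automatic [Dr].) The *product with a line problem*, or *generalized R. L. Moore problem*, asks whether $X\times\mathbb R$ must be a manifold. It goes back to Bing's theorem that the dogbone space times $\mathbb R$ is $\mathbb R^4$ [Bi].

By Edwards' theorem (see [D2]), for $n\ge4$ the question is whether $X\times\mathbb R$ has the *disjoint disks property*: any two maps of a 2-disk can be approximated by maps with disjoint images. The main known results are these.

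- $X\times\mathbb R^2$ is always a manifold (Daverman [D1]).
- $X\times\mathbb R$ is a manifold if $X$ has the disjoint arc-disk property [D1] or the disjoint homotopies property (Halverson [H]). The latter is the property $1\text{-DD}^1$ in the hierarchy of Banakh and Valov [BV].
- For $n\ge4$, $X\times\mathbb R$ is a manifold exactly when $X$ has the disjoint path concordances property (Daverman–Halverson [DH]).

Further sufficient conditions are surveyed in [HR]. The problem is recorded as open in [GV] (September 2026).

**Theorem A.** *Let $n\ge5$. Every $n$-manifold has a cell-like upper semicontinuous decomposition whose quotient $X$ is $n$-dimensional and such that $X\times\mathbb R$ fails the disjoint disks property. Thus $X\times\mathbb R^2$ is a manifold and $X\times\mathbb R$ is not.*

In particular, $X$ has neither the disjoint homotopies property nor the disjoint path concordances property.

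Let $Q$ be the Hilbert cube. Daverman and Walsh [DW2] proved that $X\times I^k\cong Q$ implies $X\times I^2\cong Q$. The exponent 2 is sharp here too.

**Theorem B.** *There is a compact absolute retract $X$ with $X\times I^2\cong Q$ and $X\times I\not\cong Q$. Its diagonal is a $Z$-set in $X\times X$.*

This answers Problem 3(3) of [BV] in the negative. We do not treat $n=3,4$, and we do not claim that our decompositions are cellular.

**Idea of the proof.** Two disjoint disks in $X\times\mathbb R$ assign a sign, "above" or "below", to pairs of their points with nearly the same image in $X$. We build $X$ from a sequence of pseudometrics on a manifold. We show that such a system of signs at one scale gives one at the preceding scale, while at the coarsest scale there is none.

To pass between scales, we force disks to follow a prescribed finite family of paths. Two points can then be compared along a path joining them. The result depends only on the homotopy class of the path, and an order argument shows that torsion elements cannot change it. We arrange that all the relevant local fundamental groups are generated by torsion.

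The construction draws on the ghastly manifolds of [DW1], the Kan–Thurston construction [KT], and the iterated use of $UV^1$ maps in [BFMW].

## 2. Results used

**(F1) Cell-like maps** [D2, L]. Maps of finite polyhedra lift approximately through cell-like maps. A finite-dimensional cell-like image of an $n$-manifold is an ANR homology $n$-manifold. A cell-like map between ANRs is a homotopy equivalence over every open set.

**(F2) Controlled $UV^k$ approximation** (Bryant–Ferry–Mio [BFM], extending Bestvina–Walsh). Let $M$ be a compact connected PL manifold of dimension at least $2k+3$. There is a constant $c$ with the following property. If $P$ is a compact polyhedron mapped to a metric space $Y$, then every $\eta$-homotopy equivalence $M\to P$ over $Y$ is $c\eta$-homotopic over $Y$ to a $UV^k$ map. Over every open subset of $P$, a $UV^k$ map induces isomorphisms on $\pi_i$ and $H_i$ for $i\le k$ [L].

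**(F3) Acyclic groups** [KT, BDH]. There is a functor $\mathcal C$ from groups to acyclic groups with a natural injection $H\to\mathcal CH$.

**(F4) Mountain climbing** [W]. If $\alpha,\beta:[0,1]\to[0,m]$ are PL maps sending $0$ to $0$ and $1$ to $m$, then $(0,0)$ and $(1,1)$ are joined by a path in $\{(s,t):\alpha(s)=\beta(t)\}$.

An *$H$-covering* is a principal covering with discrete group $H$. We enlarge its group along injections without changing notation. This preserves nontriviality of the holonomy of a loop.

## 3. Orderings and the inductive step

Let $D\subset\mathbb R^2$ be the closed disk of radius $3/4$ about $0$. Let $d$ be a continuous pseudometric on a space $M$. Write $B(x,t)$ for its open balls, and $W[t]$ for the open $t$-neighborhood of $W\subset M$.

**Definition.** Let $F,G:D\to M$ be maps and let $W\subset M$ be open. A *$(d,r)$-ordering* of $(F,G)$ over $W$ is a locally constant function
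$$o:\{(z,w): F(z),G(w)\in W,\ d(F(z),G(w))<r\}\to\{+,-\}$$
with no *alternating rectangle*, that is, no $z_1,z_2,w_1,w_2$ with
$$o(z_1,w_1)=o(z_2,w_2)=+,\qquad o(z_1,w_2)=o(z_2,w_1)=-.$$

A function of the form $\operatorname{sign}(t(z)-t'(w))$ has no alternating rectangle. We say that $o$ *has sign $\sigma$ over $V$* if it equals $\sigma$ on all pairs of its domain with $F(z),G(w)\in V$.

Call $(d,r,W)$ *admissible* if, for $x\in W[r]$ and $0<t\le10r$, the ball $B(x,t)$ is path connected and its fundamental group is generated by torsion elements.

**Proposition 1.** *Let $k\ge1$, and let $M$ be a round sphere or a Euclidean cube of dimension at least $2k+3$, with its usual metric $\operatorname{dist}$. There is $C=C(M,k)\ge100$ with the following property. Let $(d,r,W)$ be admissible, let $r'>0$, and put $\varepsilon=Cr$. Then there is $f:M\to M$ such that, with $d'(x,y)=\operatorname{dist}(fx,fy)$:*

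*(a) $f$ is homotopic to the identity by a homotopy whose tracks have $d$-diameter less than $\varepsilon$.*

*(b) For open $U$, the map $f^{-1}U\to U$ is an isomorphism on $H_i$ for $i\le k$. If $U$ is simply connected, then $f^{-1}U$ is path connected and its fundamental group is generated by torsion.*

*(c) Suppose $F,G:D\to M$ send $\partial D$ outside $W[3\varepsilon]$ and have a $(d',r')$-ordering $o$ over $W[2\varepsilon]$. Then there are $F',G':D\to M$, within $d$-distance $2\varepsilon$ of $F,G$ on $\partial D$, with a $(d,r)$-ordering $o'$ over $W$. For every $V\subset W$, if $o$ has sign $\sigma$ over $V[2\varepsilon]$, then $o'$ has sign $\sigma$ over $V$.*

All neighborhoods in this statement refer to $d$. We first deduce the theorems, and then prove the proposition in Sections 5 and 6.

## 4. Proof of the theorems

### 4.1 The construction

We treat two cases together, with $j\ge1$.

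- Case A: $M=M_j=S^n\subset\mathbb R^{n+1}$ and $k_j=1$.
- Case B: $M=Q=[-1,1]^{\mathbb N}$, $M_j=[-1,1]^{2j+3}\times0$ and $k_j=j$.

Let $p:M\to\mathbb R^2$ be given by the first two coordinates, and put $d_0(x,y)=|px-py|$. Let $\ell=[-\frac12,\frac12]\times0$. Let $W_0$ and $V_0^\pm$ be the preimages under $p$ of the open $0.01$-neighborhoods of $\ell$ and of $(\pm\frac12,0)$.

We write $\varepsilon_j=C(M_{j+1},k_{j+1})\,r_j$, and choose $r_0$ so that $\varepsilon_0=0.001$. The triple $(d_0,r_0,W_0)$ is admissible: the relevant balls are copies of $S^{n-2}\times\mathbb R^2$ in Case A and are convex in Case B.

Suppose the data with index $j$ have been chosen. Take a finite open cover $\mathcal U_{j+1}$ of $M_{j+1}$ by sets of $d_j$-diameter less than $\varepsilon_j$. In Case A, take it of multiplicity at most $n+1$. Choose $r_{j+1}$ so small that $\varepsilon_{j+1}\le\varepsilon_0$ and every subset of $M_{j+1}$ of diameter at most $100\varepsilon_{j+1}$ lies in a member of this cover.

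Apply Proposition 1 on $M_{j+1}$ to $(d_j,r_j,W_j)$ with $r'=r_{j+1}$, and call the resulting map $f_{j+1}$. In Case B, precompose it with the projection $Q\to M_{j+1}$. Set
$$d_{j+1}(x,y)=\operatorname{dist}(f_{j+1}x,f_{j+1}y),\qquad W_{j+1}=W_j[2\varepsilon_j],\qquad V^\pm_{j+1}=V_j^\pm[2\varepsilon_j],$$
using $d_j$-neighborhoods. The new triple is admissible by (b). In Case B all these data depend only on the coordinates of $M_{j+1}$, so (a)–(c) also hold with source $Q$.

By (a) and the choice of $r_{j+1}$,
$$d_{j+1}(x,y)\le100\varepsilon_{j+1}\ \Longrightarrow\ d_j(x,y)\le3\varepsilon_j.\tag{1}$$
Downward induction using (1) gives
$$d_i(x_i,x_{i+1})\le3\varepsilon_i\ \ (j\le i<l)\ \Longrightarrow\ d_j(x_j,x_l)\le6\varepsilon_j\ \text{ and }\ d_0(x_j,x_l)\le6\varepsilon_0.\tag{2}$$

Define $x\sim y$ if $d_j(x,y)\le10\varepsilon_j$ for all $j$. By (1), these closed conditions are nested, and $\sim$ is a closed equivalence relation. Let $\pi:M\to X$ be the quotient map. Then $X$ is compact and metrizable.

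The compact sets $N_j(x)=\{y:d_j(x,y)\le10\varepsilon_j\}$ form a neighborhood basis of the class of $x$. By compactness, the diameters of $\pi N_j(x)$ tend to zero uniformly in $x$.

The set $N_{j+1}(x)$ contracts in $N_j(x)$: first use the homotopy to $f_{j+1}$, and then contract along geodesics to $f_{j+1}(x)$. Hence **$\pi$ is cell-like**.

In Case A, for each $U\in\mathcal U_{j+1}$ consider the set of classes contained in $f_{j+1}^{-1}U$. These sets form an open cover of $X$ of multiplicity at most $n+1$. Its mesh tends to zero, since $f_{j+1}^{-1}U$ has $d_j$-diameter at most $3\varepsilon_j$. So $\dim X\le n$, and by (F1) $X$ is an $n$-dimensional ANR homology manifold.

### 4.2 Two disks that cannot be separated

Let $e:D\to M$ be a section of $p$, and write $z_1$ for the first coordinate of $z\in D$. We claim that the disks
$$z\mapsto(\pi e(z),z_1),\qquad z\mapsto(\pi e(z),-z_1)\tag{3}$$
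in $X\times\mathbb R$ cannot be approximated arbitrarily closely by disjoint disks.

Suppose they can. By (F1) there are disjoint approximations $(\pi F,t)$ and $(\pi G,t')$ with $F,G:D\to M$. Each class has $d_0$-diameter at most $3\varepsilon_0$. So we may assume that $pF,pG$ are within $4\varepsilon_0$ of the inclusion of $D$, and that $t,t'$ are within $0.1$ of $z_1,-z_1$.

By compactness, for large $l$ the inequality $d_l(Fz,Gw)\le10\varepsilon_l$ implies $t(z)\ne t'(w)$. Thus $\operatorname{sign}(t(z)-t'(w))$ is a $(d_l,r_l)$-ordering over $W_l$. By (2), $pV_l^\pm$ is within $0.016$ of $(\pm\frac12,0)$. So this ordering has sign $\pm$ over $V_l^\pm$.

Apply (c) for $j=l-1,\dots,0$. Its boundary hypothesis holds at every step. Indeed, by (2) the boundary maps, composed with $p$, stay within $0.01$ of the inclusion of $\partial D$, while $p(W_j[3\varepsilon_j])$ is within $0.016$ of $\ell$. We obtain $F_0,G_0$ with a $(d_0,r_0)$-ordering $o_0$ over $W_0$ that has sign $\pm$ over $V_0^\pm$.

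Approximate $pF_0$ and $pG_0$, within $r_0/10$, by PL maps in general position with respect to $\ell$. For each of them, the preimage of $\ell$ is a compact 1-manifold with an odd number of boundary points over each end of $\ell$. It therefore contains an arc whose image runs from one end of $\ell$ to the other.

Apply (F4) to these two arcs. It gives a path in the domain of $o_0$ from a pair over $V_0^-$ to a pair over $V_0^+$. This contradicts local constancy and proves the claim.

### 4.3 Theorem A

We have proved Theorem A for $S^n$. Now retain only the classes that meet $p^{-1}\{|z|\le0.8\}$, and split the others into points. The retained classes form a closed saturated set, so the new decomposition is upper semicontinuous and cell-like.

Its quotient is the union of a closed subset of $X$ and an open subset of $S^n$, and so is $n$-dimensional. It agrees with $X$ near $\pi e(D)$, so the disks (3) still cannot be separated. All nondegenerate elements lie in a compact subset of $S^n\setminus\{\text{point}\}\cong\mathbb R^n$. We can therefore place this decomposition in a chart of any $n$-manifold. ∎

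### 4.4 Theorem B

In Case B the disks (3) lie in $X\times[-1,1]$. Since $Q$ has the disjoint disks property, $X\times I\not\cong Q$.

*$X$ is an absolute retract.* A partition of unity gives maps $g_j:X\to M_j$ with $\operatorname{dist}(g_j\pi,f_j)\le4\varepsilon_j$. Homotope $g_{j+1}$ to $f_jg_{j+1}$ by (a), and then linearly to $g_j$. We have $d_j(g_{j+1}\pi x,x)\le2\varepsilon_j$, so the track of $\pi x$ stays in $N_{j-1}(x)$.

Composing these homotopies with $\pi$ and concatenating them gives a homotopy from $\pi g_j$ to $\mathrm{id}_X$, whose tracks are uniformly small for large $j$. By Hanner's domination criterion [Ha], $X$ is a contractible ANR.

*$X\times I^2\cong Q$.* By [DW2], it suffices to verify the disjoint Čech carriers property: any two homology classes of open pairs $(U_1,U_1')$ and $(U_2,U_2')$ in $X$ are carried by disjoint compact pairs.

By (F1), lift the classes to relative cycles $c_1,c_2$ in $Q$. For large $j$, project $c_i$ to $M_j$ and change its last coordinate to $(-1)^i$. This homotopy has tracks of $d_{j-1}$-diameter zero. Let $O_i$ and $O_i'$ be the open $\varepsilon_j$-neighborhoods in $M_j$ of the supports of the new cycle and of its boundary.

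By (b), the class of this cycle lifts to $(f_j^{-1}O_i,f_j^{-1}O_i')$. By (a), for large $j$ the lift represents the class of $c_i$ in $(\pi^{-1}U_i,\pi^{-1}U_i')$. The two lifts are at $d_j$-distance greater than $1$, so their images in $X$ are disjoint.

*The diagonal is a $Z$-set.* The division theorem of [BV], applied with the factor $I^2$, reduces this to showing that maps $D\to X\times X$ can be pushed off the diagonal.

An arc $J\subset X$ is nowhere dense and does not locally separate, because the same holds for the 3-cell $J\times I^2\subset Q$. Hence paths in $X$ can be made disjoint. Also, by pushing a sequence of fine 1-skeleta off $J$, a disk can be perturbed so that the preimage of $J$ has dimension at most zero.

Given $(u,v):D\to X\times X$, triangulate $D$ finely and make the images of its 1-skeleton under $u$ and $v$ disjoint. By cellular approximation in $D\times D$, and symmetry, it remains to push a cell $(u|\tau,y)$ off the diagonal rel boundary, where $\tau$ is a triangle and $y\notin u(\partial\tau)$.

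Choose a small arc $J$ from $y$ missing $u(\partial\tau)$. Perturb $u|\tau$ rel boundary so that the preimage of $J$ has dimension at most zero. On this compact preimage, choose an endpoint of $J$ different from $u(z)$, locally constantly in $z$. Extend this choice to a map $\tau\to J$ equal to $y$ on $\partial\tau$, and use it in place of $y$. ∎

## 5. Forcing disks to follow paths

Fix a PL triangulation $K$ of the manifold $M$ of Proposition 1. Write $\operatorname{st}\tau$ for the open star of a simplex.

### 5.1 The complex of components

Regard $D$ and $M$ as polyhedra, and let $\varphi:D\to M$ be a semialgebraic map. The complex $E(\varphi)$ has one simplex $(\tau,Z)$ for each simplex $\tau$ of $K$ and each component $Z$ of $\varphi^{-1}(\operatorname{st}\tau)$. The faces of $(\tau,Z)$ are the pairs $(\sigma,Z')$ with $\sigma\le\tau$ and $Z'\supset Z$.

This is a finite complex, in which different simplices may have the same vertices. Its projection to $M$ is injective on each closed simplex, and $\varphi$ has a natural lift $\tilde\varphi:D\to E(\varphi)$. Write a vertex as $a=(\bar a,Z_a)$. Call $a,a'$ *neighbors* if $Z_a\cap Z_{a'}\ne\emptyset$.

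An *edge path* is a sequence $\lambda=(v_0,\dots,v_m)$ of vertices of $K$ in which consecutive terms are equal or adjacent. Form the graph whose vertices are the pairs $(i,a)$ with $\bar a=v_i$, joining $(i,a)$ to $(i+1,a')$ when $a,a'$ are neighbors. Write
$$a\xrightarrow{\lambda}a'$$
if $(0,a)$ and $(m,a')$ lie in the same component of this graph. In that case we say that $\lambda$ *lifts from* $a$. A lift is thus allowed to backtrack along $\lambda$. The relation respects reversal and concatenation, and is unchanged by repeating a vertex of $\lambda$.

Fix a finite set $\Lambda$ of edge paths, each with $m\ge1$, containing all constant paths $(v,v)$. Call a vertex $a$ *good* if every path of $\Lambda$ starting at $\bar a$ lifts from $a$. Let $E^+(\varphi)$ be the subcomplex of simplices all of whose vertices are good.

### 5.2 Tubes

A *tube* is a PL product neighborhood $L\times\Delta\subset M$ of a compact connected codimension-two polyhedron $L=L\times0$, its *core*. Here $\Delta$ is a 2-disk. Each of our tubes will carry a label $\lambda\in\Lambda$ and will lie in the open star of the initial vertex $v_0$ of $\lambda$.

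A *sheet* is a component of the preimage of a tube in $E(\varphi)$. It lies in the open star of a unique vertex $a$ over $v_0$. Call it *bad* if $\lambda$ does not lift from $a$. Bad sheets miss $E^+(\varphi)$.

**Lemma 2.** *There is a finite disjoint family of labelled tubes, depending only on $K$ and $\Lambda$, with the following property. For every $\varphi$ and every essential loop in $E^+(\varphi)$, there are a group $H$ and an $H$-covering $\Phi$ of*
$$E(\varphi)\setminus\{\text{points of bad sheets lying over cores}\}$$
*that is nontrivial on this loop. On each bad sheet $\Phi$ is pulled back from $\Delta\setminus0$.*

*Proof.* Let $\Lambda(\tau)$ be the nonempty set of paths of $\Lambda$ starting at a vertex of $\tau$. We define complexes $T(\tau)$ inductively, with $T(\tau)=\tau$ for $\dim\tau\le1$.

For $\dim\tau\ge2$, let $T(\partial\tau)$ be the union of the complexes of the proper faces, glued as those faces are. Put
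$$B_\tau=K(\mathcal C\pi_1T(\partial\tau),1),\qquad \Pi_\tau=B_\tau^{\Lambda(\tau)}.$$
Both spaces are acyclic by (F3). Let $T(\tau)$ be the mapping cylinder of $T(\partial\tau)\to B_\tau\to\Pi_\tau$, where the second map is the diagonal.

For each $\lambda\in\Lambda(\sigma)$, attach 2-cells to $\Pi_\sigma$ along loops generating the fundamental group of its $\lambda$-th coordinate axis. Say these cells have *type* $(\sigma,\lambda)$. Let $T'(\tau)$ be $T(\tau)$ together with all these cells for $\sigma\le\tau$, and let $T'(K)$ be the union of the $T'(\tau)$.

There is a map $g:M\to T'(K)$ with $g(\tau)\subset T'(\tau)$ for all $\tau$. To see this, first cone off all the $\Pi_\sigma\subset T(\tau)$ instead of attaching 2-cells. The result is acyclic and simply connected, hence contractible. So a map to the coned version exists by induction over skeleta. Next, the inclusion of the acyclic complex $\Pi_\sigma$ into the simply connected complex $\Pi_\sigma\cup\{\text{2-cells}\}$ is null-homotopic, by obstruction theory. It therefore extends over the cone, and composing gives $g$.

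The image of $g$ meets only finitely many of the added 2-cells. After a homotopy inside these open cells, $g$ is a PL product projection over a small disk $\Delta$ in each. Our tubes are the components of the preimages of these disks. A tube arising from type $(\sigma,\lambda)$ lies in $\operatorname{st}\sigma$, and we label it $\lambda$.

Now let $E=E(\varphi)$. Form $T'(E)$ from one copy of $T'(\tau)$ for each simplex of $E$ over $\tau$. The map $g$ lifts to $\tilde g:E\to T'(E)$. Call a 2-cell of type $(\sigma,\lambda)$ in $T'(E)$ bad if $\lambda$ does not lift from the corresponding vertex of its simplex. Bad sheets are exactly those that $\tilde g$ sends into bad 2-cells.

Since simplices are contractible, there is a map $T'(E^+)\to E^+$ sending each copy of $T'(\tau)$ into its simplex. Its composite with $\tilde g|E^+$ is homotopic to the identity. Pull back to $T'(E^+)$ a principal covering of $E^+$ that is nontrivial on the given loop.

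We extend this covering to $T'(E)$ minus the centers of the bad 2-cells, treating the remaining simplices in order of dimension. Vertices and edges present no obstruction.

Consider a simplex outside $E^+$, over $\tau$, of dimension at least two. Some $\lambda\in\Lambda(\tau)$ fails to lift from the corresponding vertex of this simplex. The covering already constructed has a holonomy $\pi_1T(\partial\tau)\to H$. Enlarge $H$ to $\mathcal CH$, and extend over the mapping cylinder using
$$\pi_1\Pi_\tau\xrightarrow{\ \lambda\text{-th projection}\ }\mathcal C\pi_1T(\partial\tau)\longrightarrow\mathcal CH.$$
This is an extension by the naturality in (F3). It is trivial on the other axes, so it extends over their 2-cells. The cells on the $\lambda$-th axis are bad, and the covering extends over them after their centers are removed.

Finally, pull the resulting covering back by $\tilde g$. ∎

### 5.3 An acyclic pair

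**Lemma 3.** *There are finite acyclic pointed polyhedra $R_0\subset R$, an element $\gamma\in\pi_1R$ and a homomorphism $\theta:\pi_1R_0\to A_5$ such that:*

*(i) $\pi_1R_0$ and $\pi_1R$ are generated by torsion, and $\pi_1R_0$ normally generates $\pi_1R$.*

*(ii) For any group $H$ and $\mu_1,\dots,\mu_l\in H$, there are a group $H'\supset H\times A_5$ and homomorphisms $\rho_i:\pi_1R\to H'$ with $\rho_i(\gamma)=(\mu_i,1)$ and $\rho_i|\pi_1R_0=(1,\theta)$.*

*Proof.* Let $R_0=\Sigma$ be an acyclic spine of the punctured Poincaré homology sphere. Its fundamental group is finite and perfect, and has a surjection $\theta$ onto $A_5$.

Attach to $R_0$ two chains, each consisting of three copies of $\Sigma\times\Sigma$. In each chain, glue the diagonal of the first copy to $R_0$. Glue the diagonal of each later copy to the first factor of the preceding copy. Call the result $R$.

It is acyclic by Mayer–Vietoris, and $\pi_1R$ is generated by finite groups. The diagonal of the square of a perfect group normally generates that square. This proves (i).

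Let $\gamma=\gamma_1\gamma_2$, where $\gamma_i$ lies in the first factor of the last copy of chain $i$ and is sent by $\theta$ to a fixed involution $\iota\in A_5$.

For (ii) it suffices to treat one element $\mu$, and then amalgamate over $H\times A_5$. Amalgamating $H$ with a dihedral group along $\langle\mu\rangle$, we may write $\mu=u_1u_2$ with each $u_i$ of order two. After two more amalgamations, $u_i$ is the element $\iota$ of a subgroup $S_i\cong A_5$ of $H$.

Fix $i$. Take copies $V_1,V_2,V_3$ of $A_5\times A_5$, with diagonals $\delta_1,\delta_2,\delta_3$ and first factors $\phi_1,\phi_2,\phi_3$. Form
$$G_1=(H\times A_5)*_{A_5=\delta_1}V_1,\qquad G_2=V_2*_{\phi_2=\delta_3}V_3.$$
By the normal form theorem, $\phi_1$ and $S_i$ generate their free product in $G_1$, since both meet the amalgamated subgroup trivially. Likewise $\delta_2$ and $\phi_3$ generate their free product in $G_2$. Amalgamate $G_1$ and $G_2$ along these free products, with $\phi_1=\delta_2$ and $S_i=\phi_3$.

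The resulting group contains $H\times A_5$. The three maps $\theta\times\theta$ define a homomorphism to it from the fundamental group of chain $i$. This homomorphism extends $(1,\theta)$ and sends $\gamma_i$ to $u_i$. Amalgamating the groups for $i=1,2$ over $H\times A_5$ finishes the proof. ∎

### 5.4 The polyhedron $P$

Let $L_i\times\Delta$ be the tubes of Lemma 2, with labels $\lambda_i$. Let $\Delta_R$ be the mapping cylinder of a based loop $\partial\Delta\to R$ representing $\gamma$. After an elementary expansion of $R$, we may take this loop to be PL and embedded.

There is a map $\Delta_R\to\Delta$ that collapses $R$ to $0$ and identifies the rest radially with $\Delta\setminus0$. Replace each $L_i\times\Delta$ by $L_i\times\Delta_R$. This gives a polyhedron $P_1$ mapping to $M$.

For $\lambda_i=(v_0,\dots,v_m)$, choose a PL arc $J_i:[0,m]\to M$ such that
$$J_i(t)\in\operatorname{st}v_l\quad\text{whenever }|t-l|\le\tfrac12.\tag{4}$$
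Let it start on $L_i$, leave radially toward the base point of $\partial\Delta$, and otherwise miss all cores. By general position the arcs can be taken pairwise disjoint. Each lifts to an arc in $P_1$ starting at $(J_i(0),*)$.

For each $i$, attach $R_0\times[0,m]$ to $P_1$. Identify $*\times[0,m]$ with the lifted arc and $R_0\times0$ with $J_i(0)\times R_0$. Then cone off $R_0\times m$. We obtain a compact polyhedron $P$ and a semialgebraic map
$$q:P\to M,$$
which sends $R_0\times t$ to $J_i(t)$ and the cone to $J_i(m)$. Its fibers are points or copies of $R$, $R_0$, or the cone on $R_0$. It is a homeomorphism over the complement of the disjoint sets $L_i\cup J_i$.

**Lemma 4.** *Let $\Psi:D\to P$ be PL and put $\varphi=q\Psi$. Suppose $\varphi(\partial D)$ misses the open stars of all vertices of nonconstant paths in $\Lambda$. Then $\tilde\varphi|\partial D$ extends to a map $D\to E^+(\varphi)$.*

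*Proof.* The hypothesis puts the boundary loop in $E^+$. Suppose it is essential there, and take $\Phi$ from Lemma 2. We construct a covering of the fiber product $E\times_MP$ that is still nontrivial on the boundary of the disk $(\tilde\varphi,\Psi)$. This will be a contradiction.

For each bad sheet $S$, let $\mu_S\in H$ be the holonomy around the punctured disk. Take $H'$ and homomorphisms $\rho_S$ from Lemma 3. Over $S$, use the covering pulled back from $\Delta_R$ with holonomy $\rho_S$. Elsewhere use the pullback of $\Phi$. Since $\rho_S(\gamma)=\mu_S$, these fit together to give an $H'$-covering of $E\times_MP_1$.

It remains to extend over $Y\times R_0$ and the attached cones, for each component $Y$ of the preimage in $E$ of an arc $J_i$. Call $Y$ bad if it has a point at parameter $0$ that lies in a bad sheet.

By (4), a path in $Y$ determines a walk in the graph defining $\xrightarrow{\lambda_i}$. Consequently, if $Y$ is bad, then all its points at parameter $0$ lie in bad sheets, and $Y$ has no point at parameter $m$. In particular, **no cone is attached to $Y\times R_0$ when $Y$ is bad**.

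Over $Y\times*$, our covering comes from an $H$-covering, namely $\Phi$ continued along the initial radial segments. If $Y$ is bad, take its product with the $A_5$-covering of $R_0$ defined by $\theta$. This is an $(H\times A_5)$-covering of $Y\times R_0$. Enlarged to $H'$, it matches the existing covering at parameter $0$, because $\rho_S|\pi_1R_0=(1,\theta)$.

If $Y$ is not bad, pull back the covering from $Y$. This matches at parameter $0$ and extends over the cones.

Away from bad sheets and bad components $Y$, the resulting covering is the pullback of $\Phi$. The boundary loop avoids both, by hypothesis and (4). So its holonomy is still nontrivial. ∎

## 6. Proof of Proposition 1

### 6.1 The map $f$

Choose $K$ so fine that closed vertex stars have $d$-diameter less than $r/10$ and ordinary diameter less than $r'/10$. Call the vertices in $W[r]$ *base vertices*. For a base vertex $x$, let $K_x$ be the full subcomplex on the vertices in $B(x,11r)$. It contains $B(x,10r)$.

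Let $\Lambda$ consist of all paths $(v,v)$ and all edge paths with between $1$ and $N$ steps that lie in some $K_x$. The integer $N$ is chosen in Lemma 5 below and depends only on $K,d,r,W$. Construct $q:P\to M$ as in Section 5.

The fibers of $q$ are acyclic polyhedra, so $q$ is a homology equivalence over open sets by the Vietoris–Begle theorem. Over a connected open set or subpolyhedron, $q$ is onto on $\pi_1$, with kernel normally generated by loops in fibers. Indeed, the fibers are connected, and a covering that is trivial on each fiber is trivial near it, and so descends.

Choose disjoint regular neighborhoods $O_i$ of the sets $L_i\cup J_i$, of $d$-diameter less than $25r$. Every fiber loop over $O_i$ dies in $q^{-1}O_i$. This is because $R_0$ is coned off, $\pi_1R_0$ normally generates $\pi_1R$, and $L_i$ is connected.

Thus $q^{-1}O_i\to O_i$ is an isomorphism on $\pi_1$. By Vietoris–Begle it is also an isomorphism on the homology of universal covers, so it is a homotopy equivalence. It is a homeomorphism over the frontier of $O_i$, and hence a homotopy equivalence rel that frontier.

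It follows that $q$ has a homotopy inverse $s_0$, with both homotopies confined to the sets $O_i$ and $q^{-1}O_i$. Apply (F2), with control in the metric quotient of $(M,d)$, to deform $s_0$ to a $UV^k$ map $s:M\to P$. Put
$$f=qs.$$
Then (a) holds with $C=25c+100$. Property (b) follows from (F2), the properties of $q$ above, and Lemma 3(i).

### 6.2 Comparing along a path

Let $F,G,o$ be as in (c). Approximate $sF$ and $sG$ by PL maps and compose with $q$. We obtain maps $\varphi,\psi$ within $d$-distance $r/10$ and ordinary distance $r'/10$ of $fF,fG$. The nonconstant paths of $\Lambda$ have their vertices in $W[12r]$, so Lemma 4 applies to both maps.

From now on, letters $a$ denote vertices of $E(\varphi)$ and letters $b$ denote vertices of $E(\psi)$.

Suppose $\bar a,\bar b\in W[12r]$ are equal or adjacent. The connected set $Z_a\times Z_b$ then lies in the domain of $o$, so it has a sign $o(a,b)$. Replacing $a,b$ by neighbors preserves this sign whenever both signs are defined, because the two product sets meet. There is no alternating rectangle among vertices over a common vertex of $K$.

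Let $\lambda,\lambda'$ be edge paths with vertices in $W[12r]$, of the same length, whose corresponding vertices are equal or adjacent. Then
$$a\xrightarrow{\lambda}a',\quad b\xrightarrow{\lambda'}b'\quad\Longrightarrow\quad o(a,b)=o(a',b').\tag{5}$$
Indeed, by (F4) the two lifts can be traversed simultaneously, with backtracking, at equal indices. No step changes the sign.

Now let $a,b$ be good, and let $\lambda\in\Lambda$ run from $\bar a$ to $\bar b$ in some $K_x$. Choose $a^*,b^*$ with $a\xrightarrow{\lambda}a^*$ and $b^*\xrightarrow{\lambda}b$. By (5) we can define
$$o_\lambda(a,b):=o(a,b^*)=o(a^*,b).$$
The equality shows that this sign depends on neither choice. It has two further properties.

**Homotopy.** *If $\lambda,\lambda'\in\Lambda$ differ by an elementary homotopy in $K_x$, then $o_\lambda(a,b)=o_{\lambda'}(a,b)$.*

An elementary homotopy replaces $(u,v,w)$ by $(u,w)$, where the three vertices lie in a simplex. Rewrite the latter as $(u,u,w)$ and apply (5), lifting $\lambda$ from $a$ and the reverse of $\lambda'$ from $b$.

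**Transport.** *Let $\omega\in\Lambda$ lie in $K_x$, with good vertices $a,b$ placed over positions $i,l$ of $\omega$. Lift the remaining parts of $\omega$ from $a$ and $b$, ending at $a^+$ and $b^+$. Then*
$$o(a^+,b^+)=o_\lambda(a,b),\tag{6}$$
*where $\lambda$ is the part of $\omega$ from position $i$ to position $l$, reversed if $l<i$.*

If $i\le l$, concatenation joins $b^*$ to $b^+$ over the part of $\omega$ starting at $i$. So (5) gives $o(a,b^*)=o(a^+,b^+)$. The other case is symmetric.

### 6.3 Independence of the path

For base vertices $x,y$ with $d(x,y)<2r$, fix an edge path $\lambda_{xy}$ from $x$ to $y$ in $B(x,3r)$. It exists by admissibility. Call a path *short* if it is a concatenation of at most three paths, each an edge or one of the $\lambda_{uv}$. A short path starting at $x$ lies in $B(x,10r)$.

**Lemma 5.** *There is a choice of $N$, depending only on $K,d,r,W$, with the following property. For all such $x,y$, every short path $\lambda$ from $x$ to $y$, and all good $a,b$ over $x,y$,*
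$$o_\lambda(a,b)=o_{\lambda_{xy}}(a,b).$$

*Proof.* By admissibility, $\lambda\lambda_{xy}^{-1}$ is a product of torsion elements of $\pi_1(K_x,x)$. By the homotopy property, it therefore suffices to prove
$$o_{u\kappa}(a,b)=o_\kappa(a,b)$$
for finitely many pairs $(u,\kappa)$. Here $\kappa$ is an edge path from $x$ to $y$ in $K_x$, and $u$ is an edge loop at $x$ with $u^m\simeq1$ in $K_x$ for some $m\ge2$.

Put $h(t)=o_{u^t\kappa}(a,b)$ for $0\le t<m$, and regard $h$ as a function on $\mathbb Z/m$. Consider the path
$$\omega=(\kappa\kappa^{-1}u)^m.$$
In its $i$-th block, place $a$ at the start of $\kappa$ and $b$ at the end of $\kappa$. Transport them to the end of $\omega$, obtaining $a_i^+$ and $b_i^+$. The part of $\omega$ from the $i$-th copy of $a$ to the $l$-th copy of $b$ is homotopic to $u^{l-i}\kappa$. By (6),
$$o(a_i^+,b_l^+)=h(l-i).$$

This matrix has no alternating rectangle. Hence the sets $\{l:h(l-i)=+\}$, for $i\in\mathbb Z/m$, are totally ordered by inclusion. They all have the same size, so they coincide. Thus $h$ is constant, and in particular $h(1)=h(0)$.

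There are finitely many short paths. For each, this argument uses finitely many edge paths and elementary homotopies, all of which can be chosen in $K_x$ without reference to the disks. Take $N$ larger than all the lengths that occur. ∎

### 6.4 The coarse ordering

By Lemma 4 there are maps $\tilde F:D\to E^+(\varphi)$ and $\tilde G:D\to E^+(\psi)$ extending $\tilde\varphi|\partial D$ and $\tilde\psi|\partial D$. Let $F',G'$ be their projections to $M$. On $\partial D$ they equal $\varphi,\psi$, so they are within $d$-distance $2\varepsilon$ of $F,G$ there.

Suppose $F'z,G'w\in W$ and $d(F'z,G'w)<r$. Choose vertices $a,b$ of the smallest simplices containing $\tilde Fz,\tilde Gw$. Then $\bar a,\bar b$ are base vertices at distance less than $2r$. Define
$$o'(z,w)=o_{\lambda_{\bar a\bar b}}(a,b).$$

If $a_1$ is another vertex of the first simplex, prefix the path by the edge from $\bar a_1$ to $\bar a$. The longer path lifts from $a_1$, through $a$, to the same endpoint $a^*$. It therefore gives the same sign. By Lemma 5, $o'$ is independent of the choice of $a$. The same argument applies to $b$. The smallest simplices for nearby points contain those for $z,w$, so $o'$ is locally constant.

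Next suppose all four pairs $(z_i,w_l)$, with $i,l\in\{1,2\}$, lie in the domain of $o'$. Choose corresponding vertices $a_i,b_l$ and place them along the short path
$$\lambda_{\bar a_1\bar b_1}\,\lambda_{\bar b_1\bar a_2}\,\lambda_{\bar a_2\bar b_2}.$$
Transport all four to its end. By (6) and Lemma 5, $o(a_i^+,b_l^+)=o'(z_i,w_l)$. (For the pair $a_2,b_1$ we use the reverse of $\lambda_{\bar b_1\bar a_2}$. We include the finitely many reversed paths $\lambda_{yx}^{-1}$ in Lemma 5; they lie in $B(x,10r)$, so its proof applies unchanged.) The transported vertices lie over a common vertex of $K$. Hence $o'$ has no alternating rectangle.

Finally, $o'(z,w)=o(a,b^*)$ is a value of $o$ at a pair whose images under $F,G$ are within $d$-distance $\varepsilon+r$ of $F'(z)$. So if $o$ has sign $\sigma$ over $V[2\varepsilon]$, then $o'$ has sign $\sigma$ over $V$.

This proves (c), and completes the proofs of Proposition 1 and of Theorems A and B. ∎
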